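\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\def\H{\mathcal{H}}
\def\R{\mathbb{R}}
\def\Hyp{\mathbb{H}}
\def\S{\Sigma}
\def\Om{\Omega}
\def\s{\sigma}
\def\e{\varepsilon}
\def\de{\delta}
\def\vphi{\varphi}
\def\pa{\partial}
\def\p{\mathbf{p}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Alexandrov's reflection theorem for sets of finite perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

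\begin{abstract}
We prove Alexandrov's reflection theorem for critical points of the perimeter, with no assumption on their singularities. If a relatively compact set of finite perimeter in a warped product $N\times_f\R$ has distributional mean curvature prescribed by a smooth function on $N$, then each of its connected components is Steiner symmetric. The proof rests on an inequality for the barycenters of the vertical chords of the set. As applications, we classify the volume-constrained critical points of the perimeter in $\Hyp^{n-1}\times\R$, and those of the capillary energy for every hydrophobic contact angle. We also show that the latter classification is false in the hydrophilic regime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The method of moving planes \cite{Ale} turns a one-parameter family of reflections of the ambient space into a symmetry of any compact embedded hypersurface of constant mean curvature. It relies on Hopf's lemma, and hence on smoothness. The natural class for the underlying variational problems is that of sets of finite perimeter. There, the singular set of a critical point is only known to have zero area, and singularities do occur, as two tangent balls show.

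Two ways around this difficulty are known; they are reviewed in section \ref{sec problem}. The first, due to Delgadino and Maggi \cite{DM}, replaces reflections by the Heintze--Karcher inequality. It needs no regularity, but it applies to problems whose solutions are umbilical. The second, due to Haslhofer, Hershkovits and White \cite{HHW}, implements moving planes for varifolds. It has a much wider geometric scope, but it assumes that all tangent cones have multiplicity one and small singular sets. To our knowledge, it has remained open whether the reflection theorem itself holds for arbitrary critical sets. Our main result, Theorem \ref{thm main}, shows that it does.

The idea comes from the work of Cagnetti, Colombo, De Philippis and Maggi \cite{CCDM} on equality cases in Steiner's inequality. For a set whose vertical sections are segments, they read symmetry off the barycenter of the sections. They prove that this function has generalized bounded variation away from the vanishing sections, and that its approximate gradient is zero in the equality case. They then ask whether the set carrying its singular derivative can disconnect the base. We apply this scheme to the barycenter of \emph{each} vertical chord of a critical set. The role of Steiner's inequality is taken by a new inequality (Theorem \ref{thm ineq}), in which critical sets are automatically equality cases; see section \ref{sec bary}.

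In section \ref{sec class} we state two applications. We classify critical sets in $\Hyp^{n-1}\times\R$ (Theorem \ref{thm HxR}), where the solutions are not umbilical. We also classify critical points of the capillary energy in the whole hydrophobic regime (Theorem \ref{thm cap}), and give a counterexample in the hydrophilic one (Proposition \ref{prop example}). These last two results answer questions left open by De Rosa, Neumayer and Resende \cite{DNR}.

\subsection{Critical sets and the symmetry problem}\label{sec problem}
Let $n\ge2$. We work in $M=N\times\R$, write $x=(z,y)$ and $\p x=z$, and call the $y$-direction \emph{vertical}. Two settings are treated at once.
\begin{enumerate}
\item[(R)] $N$ is a smooth Riemannian manifold of dimension $n-1$ without boundary, $f$ is a smooth positive function on $N$, and $M$ carries the metric $g_N+f^2dy^2$. We set $\Pi=\emptyset$, $\s=0$ and $w=0$.
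\item[(C)] $N=\{z\in\R^{n-1}:z_1\ge0\}$ and $f=1$, so that $M$ is a closed Euclidean half-space with wall $\Pi=\{x_1=0\}$. We fix $\s\in(-1,1)$ and set $w=\s e_1$. Note that the vertical direction is parallel to the wall.
\end{enumerate}
In both settings, vertical translations and the reflections $y\mapsto 2c-y$ are isometries. We put $M^\circ=M\setminus\Pi$ and $dm=f\,d{\rm vol}_N$, so that the volume element of $M$ is $dm\,dy$. Topological notions are relative to $M$ or $N$. We denote by $\nu$ the outer unit normal of a set of finite perimeter $E$, and by $\Div^E$ the tangential divergence on its reduced boundary $\pa^*E$.

\begin{definition}
Let $h\in C^\infty(M)$. A relatively compact set of finite perimeter $E\subset M$ is \emph{$h$-critical} if
\begin{equation}\label{crit}
\int_{\pa^*E\cap M^\circ}\big(\Div^EX-h\,X\cdot\nu\big)\,d\H^{n-1}+\s\int_{\pa^*E\cap\Pi}\Div^\Pi X\,d\H^{n-1}=0
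\end{equation}
for every compactly supported $C^1$ vector field $X$ tangent to $\Pi$.
\end{definition}

This is the Euler--Lagrange equation of $P(E;M^\circ)+\s P(E;\Pi)-\int_Eh$. A constant $h$ is the Lagrange multiplier of a volume constraint. In setting (C), the contact angle $\theta$ of a smooth solution satisfies $\cos\theta=-\s$. The regime $\s\ge0$ is called \emph{hydrophobic}, and the regime $\s<0$ \emph{hydrophilic}.

\begin{remark}\label{rem rep}
Let $\S$ be the closure of $\pa^*E\cap M^\circ$. As shown in section \ref{sec density}, an $h$-critical set is equivalent to the open set of those $x\in M$ having a neighborhood almost all of which lies in $E$. This open set has boundary $\S$. We always use this representative, and connected components refer to it.
\end{remark}

For smooth hypersurfaces, moving planes give the classification of solutions with constant $h$ in $\Hyp^{n-1}\times\R$ (Hsiang and Hsiang \cite{HH}) and in setting (C) (Wente \cite{Wen}). The following three theorems are the closest known results without smoothness.

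\begin{theoremletter}[\cite{DM,MS}]\label{thm A}
In $\R^n$ and in $\Hyp^n$, a relatively compact set of finite perimeter with constant distributional mean curvature is a finite union of disjoint balls with equal radii.
\end{theoremletter}

Maggi and Santilli \cite{MS} also treat the warped products of Brendle \cite{Bre}, and anisotropic versions are proved in \cite{DKS}. All these proofs follow the Heintze--Karcher method of Montiel and Ros \cite{MR}.

\begin{theoremletter}[\cite{HHW}]\label{thm B}
Let $V$ be an integral $(n-1)$-varifold in $\Hyp^{n-1}\times\R$ with constant mean curvature and compact connected support. Assume that $V$ is \emph{tame}: each of its tangent cones is smooth with multiplicity one outside an $\H^{n-2}$-negligible set. Then $V$ is smooth and rotationally invariant about a vertical axis.
\end{theoremletter}

Tameness excludes two tangent spheres, which arise as limits of smooth boundaries with almost constant mean curvature; see the discussion in \cite{MS}. Other non-smooth versions of moving planes concern Plateau-type singularities \cite{BM} and nonlocal curvatures \cite{BF}.

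\begin{theoremletter}[\cite{DNR}]\label{thm C}
In setting {\rm(C)}, let $E$ have finite perimeter and volume and satisfy \eqref{crit} with constant $h$. If $0\le\s<1/2$, then $E$ is a finite union of disjoint balls and spherical caps of contact angle $\theta$, all with the same radius. The same holds for $1/2\le\s<1$ provided that $\H^{n-1}(\{x\in\S\cap\Pi\cap\pa^*E:\nu(x)=-e_1\})=0$.
\end{theoremletter}

Earlier, Xia and Zhang \cite{XZ} had treated all angles, assuming a smooth contact line and a small singular set. It is observed in \cite{DNR} that the hydrophilic case cannot be decided by a local analysis at the wall, and that case is left open.

\subsection{Barycenters of chords and the reflection theorem}\label{sec bary}
Let $E$ be $h$-critical. The \emph{chord} through $x=(z,y)\in E$ is the connected component $(a(x),b(x))$ of $\{t:(z,t)\in E\}$ that contains $y$. Its \emph{barycenter} is
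\[
\beta=\frac{a+b}2\,.
\]
There is an open set $N_0\subset N$ of full measure over which $\S$ is locally a finite union of disjoint smooth graphs (section \ref{sec density}). Over $N_0$, we let $\nu^+$ and $\nu^-$ be the horizontal components of $\nu$ at the endpoints $(z,b)$ and $(z,a)$, and we let $h^+$ and $h^-$ be the values of $h$ at these points. With $A(q)=q/\sqrt{1+|q|^2}$ we have
\begin{equation}\label{nupm}
\nu^+=A(-f\nabla b)\,,\qquad \nu^-=A(f\nabla a)\,.
\end{equation}
All these quantities are constant along chords. We write $\sum$ for the sum over the chords above a given $z\in N_0$.

\begin{theorem}\label{thm ineq}
Let $E$ be $h$-critical, in setting {\rm(R)}, or in setting {\rm(C)} with $\s\ge0$. Then $a,b,\beta\in BV_{loc}(E)$, and the formula
\begin{equation}\label{lambda}
\lambda^\pm(\vphi)=-\int_E\big((\nu^\pm+w)\cdot\nabla\vphi+h^\pm\vphi\big)\,,\qquad\vphi\in C^1_c(E)\,,
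\end{equation}
defines two non-negative Radon measures on $E$. Moreover,
\begin{equation}\label{main ineq}
\frac{\lambda^+(E)+\lambda^-(E)}2+\int_{N_0}\sum(\nu^--\nu^+)\cdot\nabla\beta\,dm\le\int_{N_0}\sum\beta\,(h^+-h^-)\,dm\,.
\end{equation}
\end{theorem}

By \eqref{nupm} and the strict monotonicity of $A$,
\begin{equation}\label{monotone}
(\nu^--\nu^+)\cdot\nabla\beta\ge0\,,\qquad\text{with equality only if }\nabla\beta=0\,.
\end{equation}
Suppose that $h$ does not depend on $y$. Then the right-hand side of \eqref{main ineq} is zero, and both terms on the left must vanish. The second term controls the gradient of $\beta$. The first one will control its jumps and its Cantor part. This leads to our main result.

\begin{theorem}\label{thm main}
Let $E$ be $h$-critical, in setting {\rm(R)}, or in setting {\rm(C)} with $\s\ge0$, and assume that $h$ does not depend on $y$. Then for every connected component $\Om$ of $E$ there exist $c\in\R$ and $v:\p(\Om)\to(0,\infty)$ such that
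\[
\Om=\big\{(z,y):z\in\p(\Om)\,,\ |y-c|<v(z)\big\}\,.
\]
The function $v$ is smooth in $\p(\Om\cap M^\circ)$ outside a relatively closed set of Hausdorff dimension at most $n-8$, which is empty if $n\le7$.
\end{theorem}

\begin{remark}\label{rem Y}
The sign of $\s$ is used only to prove the following one-sided form of Young's law:
\begin{enumerate}
\item[(Y)] if $x\in\S\cap\Pi$, and $G\subset\R^n$ is a smooth open set with $x\in\pa G$ and $G\cap M\subset E$ near $x$, then $-\nu_G(x)\cdot e_1\notin(\s,1)$.
\end{enumerate}
Theorems \ref{thm ineq} and \ref{thm main} thus hold for $\s<0$ too, if (Y) is assumed. Viscosity conditions of this type are used in \cite{DNR}.
\end{remark}

\begin{remark}
Inequality \eqref{main ineq} is also useful when $h$ depends on $y$. For instance, let $M=\R^n$ and let $h$ be a strictly decreasing function of $|x|$. Then $\beta(h^+-h^-)<0$ unless $\beta=0$. Hence $\beta=0$ a.e., for every choice of the vertical direction, and $E$ is a ball centered at the origin.
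\end{remark}

\begin{remark}
For smooth hypersurfaces made of exactly two graphs, Li, Yan and Yao \cite{LYY} prove symmetry by using $\beta\,\pa_y$ as a variation, together with \eqref{monotone}. Moving each chord with velocity $-\beta$ is also the principle of Brock's continuous Steiner symmetrization \cite{Bro}. For us this variation is not admissible, because $\beta$ may be discontinuous and nothing is known about $\S$ near its singular set. We split it as $\beta=y+(\beta-y)$. The field $y\,\pa_y$ is smooth. The field $(\beta-y)\pa_y$ points into $E$, so its effect can be estimated using only barriers from inside $E$. The resulting comparison of an inequality with a Minkowski-type identity is a one-directional analogue of the method of \cite{MR}.
\end{remark}

\subsection{Classification of critical sets}\label{sec class}
Let $n\ge3$ and $h>0$, and set
\begin{equation}\label{s}
s_h(\rho)=\frac h{\sinh^{n-2}\rho}\int_0^\rho\sinh^{n-2}r\,dr\,.
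\end{equation}
This function increases from $0$ to $h/(n-2)$. If $h>n-2$, let $R_h$ be the solution of $s_h(R_h)=1$. Given $o\in\Hyp^{n-1}$, write $\rho=\dist(\xi,o)$ and define
\[
\mathcal B_h=\Big\{(\xi,t)\in\Hyp^{n-1}\times\R:\rho<R_h\,,\ |t|<\int_\rho^{R_h}\frac{s_h}{\sqrt{1-s_h^2}}\Big\}\,.
\]
The boundary of $\mathcal B_h$ is the rotational sphere of mean curvature $h$ found in \cite{HH}.

\begin{theorem}\label{thm HxR}
Let $n\ge3$, and let $E\subset\Hyp^{n-1}\times\R$ have finite perimeter, finite positive volume, and constant distributional mean curvature $h$. Then $h>n-2$, and $E$ is a finite union of disjoint isometric copies of $\mathcal B_h$.
\end{theorem}

This removes tameness from Theorem \ref{thm B} for boundaries of sets. We make no claim about varifolds that are not boundaries.

\begin{theorem}\label{thm cap}
In setting {\rm(C)}, let $n\ge3$ and $0\le\s<1$. Let $E$ have finite perimeter and finite positive volume, and satisfy \eqref{crit} with constant $h$. Then $h>0$, and $E$ is a finite union of disjoint sets $M\cap B_R(x_j)$, where $R=(n-1)/h$ and, for each $j$, either $x_j\cdot e_1\ge R$ or $x_j\cdot e_1=\s R$.
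\end{theorem}

\begin{remark}
We deduce Theorem \ref{thm cap} from Theorem \ref{thm main}. Lemma \ref{lem density} below shows that the extra hypothesis in Theorem \ref{thm C} is always satisfied. This gives a second proof, which also covers $n=2$.
\end{remark}

\begin{proposition}\label{prop example}
In setting {\rm(C)}, let $n\ge3$ and $-1<\s<-\frac{2n-4}{2n-3}$. Then there is an $h$-critical set, with $h=n-1$, one of whose components is a ring bounded by a piece of nodoid. In particular, the conclusions of Theorems \ref{thm main} and \ref{thm cap} fail.
\end{proposition}

This range of $\s$ is not claimed to be optimal, and we do not know whether counterexamples exist for every $\s<0$.

\section{Notions from Geometric Measure Theory}\label{sec gmt}
We refer to \cite{AFP,Mag,Sim} for sets of finite perimeter and varifolds. In this section $E$ is $h$-critical and, unless otherwise stated, $\s\in(-1,1)$ is arbitrary. We set
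\[
\mu=\H^{n-1}\llcorner(\pa^*E\cap M^\circ)\,,\qquad W=\pa^*E\cap\Pi\,,\qquad W'=\Pi\setminus W\,,
\]
so that $\S=\spt\mu$. The vertical component of $\nu$ is $\nu_y=\nu\cdot\pa_y/f$. Constants may depend on $M$, $\s$, $h$ and $E$, but not on points or radii.

\subsection{Density estimates and regularity}\label{sec density}
By the monotonicity formula \cite[\S17]{Sim} there are $c_0,r_0>0$ such that
\begin{equation}\label{int density}
\mu(B_r(x))\ge c_0\,r^{n-1}\qquad\text{for }x\in\S\,,\ r\le\min\{r_0,\dist(x,\Pi)\}\,.
\end{equation}
In setting (C), consider the signed measures $\tau=\mu+\s\H^{n-1}\llcorner W$ and $\tau'=\mu-\s\H^{n-1}\llcorner W'$. They differ by $\s\H^{n-1}\llcorner\Pi$, and one of them dominates $\mu$. Radial fields centered at a point $x_0\in\Pi$ are admissible in \eqref{crit}. They give the boundary monotonicity formula \cite{KT}: for balls centered at $x_0$ and $0<s<r\le1$,
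\begin{equation}\label{bdry mono}
\frac{\tau(B_s)}{s^{n-1}}+\int_{B_r\setminus B_s}\frac{|(x-x_0)\cdot\nu|^2}{|x-x_0|^{n+1}}\,d\mu\le\frac{\tau(B_r)}{r^{n-1}}+Cr\,,\qquad\mu(B_r)\le Cr^{n-1}\,.
\end{equation}
The same holds with $\tau'$ in place of $\tau$.

The next lemma extends \eqref{int density} up to the wall. A closely related estimate for capillary varifolds of small density is proved in \cite[Theorem 1.1]{DEGL}. For boundaries of sets there is a short direct argument.

\begin{lemma}\label{lem density}
There are $c,r_1>0$ such that $\mu(B_r(x))\ge c\,r^{n-1}$ for every $x\in\S$ and $r\le r_1$.
\end{lemma}

\begin{proof}
Only setting (C) has to be considered. Fix $\de\in(0,1/32)$ with $8^n\de\le(1-|\s|)/2$, and set $\eta=c_0\de^{n-1}$. Given $x_0\in\Pi$, let $B_r=B_r(x_0)$, $\Theta(r)=r^{1-n}\mu(B_r)$, and
\[
Q_r=B_{r/2}\cap\{x_1>\de r\}\,.
\]

\noindent{\it Step one:} Let $r\le r_0$ and $\Theta(r)\le\eta$. If $x\in\S\cap B_{r/2}$ and $x_1>0$, then $B_{x_1}(x)\subset B_r$, so \eqref{int density} gives $x_1\le\de r$. Thus $\S\cap Q_r=\emptyset$, and $Q_r$ is filled, up to a null set, either by $E$ or by its complement.

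Suppose that it is filled by $E$, and let $s\le r/4$. By one-dimensional slicing \cite[\S3.11]{AFP}, for a.e. $\xi\in W'\cap B_s$ the segment $\{\xi+te_1:0<t\le\de r\}$ meets $\pa^*E$. Hence
\begin{equation}\label{cover}
\H^{n-1}(W'\cap B_s)\le\mu(B_{s+\de r})\qquad\text{for }s\le r/4\,.
\end{equation}

\noindent{\it Step two:} We claim that there are $\e,r_1>0$ such that, if $r\le r_1$ and $\Theta(r)\le\e$, then $x_0+te_1\notin\S$ for $0<t<r/2$.

Take $\e\le\eta$. We assume that $E$ fills $Q_r$; in the other case one argues with $W$ and $\tau$ in place of $W'$ and $\tau'$. By \eqref{cover}, $\tau'(B_{r/4})\le2\e r^{n-1}$. Hence, by \eqref{bdry mono},
\[
\tau'(B_s)\le C(\e+r)\,s^{n-1}\qquad\text{for every }s\le r/4\,.
\]
Let $\rho_j=8^{-j}r$, and suppose that $\Theta(\rho_j)\le\eta$ and that $E$ fills $Q_{\rho_j}$. By averaging, there is $s\in[\rho_j/8,\rho_j/4]$ with $\mu(B_{s+\de\rho_j}\setminus B_s)\le8\de\,\mu(B_{\rho_j})$. By \eqref{cover} at scale $\rho_j$,
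\[
(1-|\s|)\,\mu(B_s)\le\tau'(B_s)+8\de\,\mu(B_{\rho_j})\,.
\]
Therefore $(1-|\s|)\,\Theta(\rho_{j+1})\le C(\e+r)+8^n\de\eta$. If $\e$ and $r_1$ are small, this gives $\Theta(\rho_{j+1})\le\eta$. Since $Q_{\rho_{j+1}}$ meets $Q_{\rho_j}$, it is also filled by $E$. By induction $\S$ misses every $Q_{\rho_j}$, and these sets cover the segment in the claim.

\medskip
\noindent{\it Step three:} Let $x\in\S$ and $r\le r_1$. If $x_1\ge r/8$ we use \eqref{int density}. Otherwise, suppose that $\mu(B_r(x))\le\e(r/2)^{n-1}$. Step two then applies, with radius $r/2$, at every $x_0\in\Pi$ within distance $r/8$ of the projection of $x$ on $\Pi$. So $\mu$ vanishes near $x$, which contradicts $x\in\spt\mu$.
\end{proof}

Lemma \ref{lem density} and the standard density theorem give
\begin{equation}\label{null}
\H^{n-1}\big(\S\setminus(\pa^*E\cap M^\circ)\big)=0\,,\qquad\text{and in particular}\qquad\H^{n-1}(\S\cap\Pi)=0\,.
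\end{equation}
Since $1_E$ is locally constant a.e. off $\S$, this justifies Remark \ref{rem rep}. It also shows that $W$ is $\H^{n-1}$-equivalent to $E\cap\Pi$. By Allard's theorem \cite{All} and elliptic regularity, $\pa^*E\cap M^\circ$ is relatively open in $\S$, and it is a smooth hypersurface of mean curvature $h$ with $E$ on one side. We call its points \emph{regular}.

The points of $\S$ that are not regular, or at which $\nu_y=0$, form a compact set. Its projection on $N$ is negligible, by \eqref{null} and the area formula. We let $N_0$ be the complement of this projection in $\p(M^\circ)$, and we set $\Gamma=\S\cap\p^{-1}(N_0)$. Over $N_0$ the set $\S$ is locally a finite union of disjoint smooth graphs. Again by the area formula,
\begin{equation}\label{vertical}
\nu_y=0\qquad\mu\text{-a.e. on }\S\setminus\Gamma\,.
\end{equation}

\begin{remark}\label{rem bounded}
If $h$ is constant and $M$ is a half-space or $\Hyp^{n-1}\times\R$, the proof of Lemma \ref{lem density} does not use that $E$ is bounded. In these cases, finite perimeter forces $\S$ to be bounded, and finite volume then forces $E$ to be bounded.
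\end{remark}

\subsection{Barriers}
We say that a smooth open set $G$ \emph{touches $E$ from inside at $x$} if $x\in\S\cap\pa G$ and $G\cap M\subset E$ near $x$. In setting (C), $G$ is a subset of $\R^n$. We denote by $H_G$ the mean curvature of $\pa G$, with the sign that makes it positive for Euclidean balls.

A version of the following lemma is proved in \cite{DNR} by classifying blow-ups. We give a different proof.

\begin{lemma}\label{lem young}
If $\s\ge0$, then {\rm(Y)} holds.
\end{lemma}

\begin{proof}
Suppose that $G$ touches $E$ from inside at $0\in\Pi$, with $\nu_G(0)=-\kappa e_1+\sqrt{1-\kappa^2}\,e_2$ and $\s<\kappa<1$. Here $e_2$ is a unit vector parallel to $\Pi$. Let $\rho=(x_1^2+x_2^2)^{1/2}$. The set $\S\cap B_r$ lies within $o(r)$ of the wedge $\{x_1\ge0,\ x\cdot\nu_G(0)\ge0\}$, so that
\begin{equation}\label{wedge}
x_2\ge\kappa\rho-o(r)\qquad\text{on }\S\cap B_r\,.
\end{equation}
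Let $g\ge0$ be smooth, radial, supported in $B_1$, and equal to $1$ on $B_{1/2}$. Let $\gamma\in C^\infty_c(\R^n)$ satisfy $\nabla\gamma=-g\,x$, and write $g_r=g(\cdot/r)$. Testing \eqref{crit} with $\gamma(x/r)e_2$, we get
\[
\int g_rx_2\,d\mu=\s\int_{W'}g_rx_2\,d\H^{n-1}+\int g_r\,(x\cdot\nu)\,\nu_2\,d\mu+O(r^{n+1})\,.
\]
The last integral is $o(r^n)$, by \eqref{bdry mono} and the Cauchy--Schwarz inequality. The field $g_r\,(x_2e_1-x_1e_2)$ is divergence free. The divergence theorem on $M\setminus E$ thus gives
\[
\int_{W'}g_rx_2\,d\H^{n-1}\le\int g_r\,\rho\,d\mu\,.
\]
Since $\s\ge0$, these two relations and \eqref{wedge} yield $(\kappa-\s)\int g_r\rho\,d\mu=o(r^n)$. Hence, for every $\de>0$,
\[
\mu(B_{r/2}\cap\{\rho>\de r\})=o(r^{n-1})\,.
\]
The set $B_{r/2}\cap\{\rho\le\de r\}$ is covered by $C\de^{2-n}$ balls of radius $2\de r$ centered on $\Pi$. By \eqref{bdry mono} its measure is at most $C\de r^{n-1}$. Thus $\mu(B_{r/2})=o(r^{n-1})$, against Lemma \ref{lem density}.
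\end{proof}

The weak maximum principle for varifolds \cite{Whi} states that, if $G$ touches $E$ from inside at $x\in M^\circ$, then $H_G(x)\ge-\Lambda$, where $\Lambda$ bounds $|h|$ near $\S$. We need the sharp form of this bound. In the interior it is essentially known \cite{Sch,MS}, and we prove it by the Alexandrov--Bakelman--Pucci argument \cite[Chapter 3]{CC}.

\begin{lemma}\label{lem barrier}
Let $G$ touch $E$ from inside at $x_0$. If $x_0\in\Pi$, assume also that {\rm(Y)} holds and that $-\nu_G(x_0)\cdot e_1>\s$. Then $H_G(x_0)\ge h(x_0)$.
\end{lemma}

\begin{proof}
Suppose that $H_G(x_0)<h(x_0)$. After shrinking $G$ slightly, we may assume that $x_0$ is the only point of $\overline G\cap(M\setminus E)$ in a neighborhood of $x_0$.

\medskip
\noindent{\it Step one:} Let $x_0\in M^\circ$. Choose coordinates $(\xi,t)\in\overline B\times[-\e,\e]$ centered at $x_0$ in which $G=\{t<0\}$, where $B\subset\R^{n-1}$ is a ball. Let $\omega(\xi)$ be the least $t$ such that $(\xi,t)\notin E$ or $t=\e$. Then $\omega$ is lower semicontinuous, $\omega(0)=0$, and $\omega>0$ elsewhere. Let $\mathcal A$ be the compact set of all minimum points in $\overline B$ of the functions $\omega(\xi)-q\cdot\xi$ with $|q|\le\de$. For small $\de$, the points $(\xi,\omega(\xi))$ with $\xi\in\mathcal A$ belong to $\S$, and they tend to $x_0$ as $\de\to0$.

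We claim that $|\mathcal A|>0$. Let a smooth function $\phi$ touch $\omega$ from below at a point of $\mathcal A$, with $|\nabla\phi|\le1$ there. The weak maximum principle, applied to $\{t<\phi\}$, gives
\begin{equation}\label{pucci}
\alpha_{ij}\,\pa_{ij}\phi\le C
\end{equation}
at that point, for a matrix $(\alpha_{ij})$ with ellipticity constants independent of $\phi$. Consider the semiconcave functions
\[
\omega_k(\xi)=\min_{\zeta\in\overline B}\big\{\omega(\zeta)+k|\xi-\zeta|^2\big\}\,.
\]
Let $\mathcal A_k$ be the set of minimum points in $\R^{n-1}$ of $\omega_k(\xi)-q\cdot\xi$ with $|q|\le\de$. These points have the form $\zeta+q/2k$ with $\zeta\in\mathcal A$. On $\mathcal A_k$ the function $\omega_k$ is differentiable, its gradient is Lipschitz, and the image of the gradient is $\{|q|\le\de\}$. At a.e. point of $\mathcal A_k$ it is twice differentiable, with $\nabla^2\omega_k\ge0$. A function that touches $\omega_k$ from below at $\zeta+q/2k$ touches $\omega$ from below at $\zeta$, after a translation. So \eqref{pucci} gives $0\le\nabla^2\omega_k\le C$ a.e. on $\mathcal A_k$. By the area formula $\de^{n-1}\le C|\mathcal A_k|$, and the claim follows as $k\to\infty$.

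By the claim and \eqref{null}, $(\xi,\omega(\xi))$ is a regular point for some $\xi\in\mathcal A$. At this point a set $\{t<q\cdot\xi+{\rm const}\}$ with $|q|\le\de$ touches $E$ from inside, so its mean curvature is at least $h$. Letting $\de\to0$ we find $H_G(x_0)\ge h(x_0)$, a contradiction.

\medskip
\noindent{\it Step two:} Let $x_0\in\Pi$. By (Y), $\nu_G(x_0)=-e_1$. Write $x=(x_1,x')$ and, near $x_0$, $G=\{x_1>\phi(x')\}$. For small $q\in\R^{n-1}$, let $x_q$ maximize $x_1-\phi(x')-q\cdot x'$ over the points of $M\setminus E$ in a small closed ball centered at $x_0$. Then $x_q\to x_0$ as $q\to0$, and a superlevel set $G_q$ of this function touches $E$ from inside at $x_q$.

If $x_q\in\Pi$, then (Y) forces $q=-\nabla\phi(x_q')$. Since $\S\cap\Pi$ is negligible, such vectors $q$ form a null set. We can therefore let $q\to0$ with $x_q\in M^\circ$. Step one gives $H_{G_q}(x_q)\ge h(x_q)$, and we reach a contradiction again.
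\end{proof}

\section{The barycenter inequality}\label{sec ineq}
In this section $E$ is $h$-critical and, in setting (C), satisfies (Y). In section \ref{sec endpoints} we show that the upper endpoint of the chords is a supersolution of the prescribed mean curvature equation, across all its discontinuities. In section \ref{sec calib} we deduce Theorem \ref{thm ineq}.

\subsection{The endpoints of chords}\label{sec endpoints}
Let $F(\xi)=|\xi|+w\cdot\xi$, so that $F(\xi)\ge(1-|\s|)|\xi|$.

\begin{proposition}\label{prop super}
Let $B\subset N$ be open, with $B\times\{y_0\}\subset E$. Regard $b$, $\nu^+$, $h^+$ as functions on $B$ by evaluating them at $(z,y_0)$, and let $\nu_y^+(z)=\nu_y(z,b(z))$. Then
\[
U=\{(z,y):z\in B\,,\ y<b(z)\}
\]
has locally finite perimeter in $B\times\R$. For every non-negative $\vphi\in C^1_c(B)$ and every $T\ge\max_\S y$,
\begin{equation}\label{key}
\int_{\pa^*U\cap M^\circ}\vphi\,F(\nu_U)\,d\H^{n-1}\le\int_B\Big[\vphi\,\frac{\nu_y^+}f-(T-b)\big((\nu^++w)\cdot\nabla\vphi+h^+\vphi\big)\Big]\,dm\,.
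\end{equation}
In particular,
\begin{equation}\label{super}
\int_B\big((\nu^++w)\cdot\nabla\vphi+h^+\vphi\big)\,dm\le0\,.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step one:} We introduce the upward shadow of the complement of $E$,
\[
K=\big\{(z,y):y\ge y_0\,,\ \{z\}\times[y_0,y]\not\subset E\big\}\,.
\]
This set is closed, it is mapped into itself by upward translations, and over $B$ it coincides with $\{y\ge b(z)\}$. In setting (R) let $u=\dist(\cdot,K)$. In setting (C) we use, as in \cite{XZ,DNR}, the shifted distance
\[
u(x)=\inf\big\{t>0:B_t(x+tw)\cap K\ne\emptyset\big\}\,,\qquad x\in\R^n\,.
\]
A point $k\in K$ that realizes $u(x)$ will be called a \emph{foot} of $x$.

Fix an open set $B'$ with $\spt\vphi\subset B'\Subset B$, and choose $r_2>0$ so small that the following holds. First, $u\ge r_2$ on $B'\times\{y_0\}$. Second, each $x\in B'\times\R$ with $u(x)<r_2$ has a foot, and all its feet lie over $B$. Third, in setting (R), $r_2$ is smaller than the injectivity radius at the points of $B'\times\R$. We replace $u$ by $\min\{u,r_2\}$, and for $r<r_2$ we set
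\[
V_r=\{x\in B'\times\R:0<u(x)<r\}\,.
\]
For $z\in B'$, the function $u(z,\cdot)$ is Lipschitz and non-increasing. It equals $r_2$ for $y\le y_0$, and it vanishes exactly for $y\ge b(z)$. Moreover $F(-\nabla u)\le1$ a.e., with equality a.e. in $V_r$. On $V_r$ the function $u$ is locally semiconcave, being locally an infimum of functions with uniformly bounded Hessians. The field
\[
Y=w-\frac{\nabla u}{|\nabla u|}
\]
satisfies, a.e. in $V_r$,
\begin{equation}\label{Y}
-Y\cdot\nabla u=1\,,\qquad Y\cdot\xi\le F(\xi)\quad\text{for every }\xi\,.
\end{equation}
In setting (C) we also have $Y=(k-x)/u(x)$, where $k$ is the foot of $x$.

\medskip
\noindent{\it Step two:} For a suitable constant $C$, let
\[
h_r(z)=\inf\big\{h(z',b(z')):z'\in B\,,\ \dist(z,z')<2r\big\}-Cr\,.
\]
We claim that
\begin{equation}\label{divY}
-\int Y\cdot\nabla\psi\ge\int h_r\,\psi\qquad\text{for every Lipschitz }\psi\ge0\text{ with compact support in }V_r\,.
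\end{equation}

Let $x\in V_r\cap M^\circ$ be a point where $u$ is twice differentiable. Let $t=u(x)$, and let $k=(z',y')$ be the foot of $x$. Choose a smooth function $\phi\le u$ near $x$, with $\phi(x)=t$ and $\nabla^2\phi(x)=\nabla^2u(x)-\e\,{\rm Id}$. Let $S$ be the hypersurface $\{\phi=t\}$ near $x$, translated by $tw$ in setting (C), and oriented towards $k$. All points of $S$ are at distance at least $t$ from $K$.

The function $u$ is touched from above at $x$ by the (shifted) distance from the single point $k$. Hence $S$ is tangent to the sphere $\pa B_t(k)$, and has strictly larger second fundamental form at the point of tangency. Consequently $S$ has no focal point on the segment from that point to $k$, the endpoint $k$ included. Near this segment, the parallel hypersurfaces $S_s$, $0\le s\le t$, are thus smooth. Those with $s<t$ miss $K$. Near $k$ they sweep out a smooth open set $G$, disjoint from $K$, whose boundary $S_t$ passes through $k$.

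Translate $G$ downwards by $y'-b(z')\ge0$. The translated set touches $E$ from inside at $(z',b(z'))\in\S$. Indeed, the points of $M\setminus E$ near $(z',b(z'))$ belong to $K$, and so do their upward translates. If $k\in\Pi$, then $\nu_G(k)=(k-x-tw)/t$, so that $-\nu_G(k)\cdot e_1=\s+x_1/t>\s$. In every case, Lemma \ref{lem barrier} gives
\[
H_G(k)\ge h(z',b(z'))\,.
\]
By the Riccati equation, the mean curvature of $S_s$ has $s$-derivative at most $-{\rm Ric}(\nu,\nu)\le C$. Letting $\e\to0$, we conclude that the pointwise mean curvature of the level set $\{u=t\}$ at $x$ is at least $h_r(\p x)$.

In setting (R) this mean curvature equals $-\Delta u(x)$, because $u$ is affine along the segment from $x$ to $k$. The singular part of $-\Delta u$ is non-negative by semiconcavity, and \eqref{divY} follows.

In setting (C) it equals $-{\rm tr}\,(\nabla^2F(-\nabla u)\,\nabla^2u)$. Let $\Phi$ be a smooth convex function that differs from $F$ by a constant near $\{F=1\}$, and let $u_\de$ be mollifications of $u$. The functions
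\[
\Div\big(\nabla\Phi(-\nabla u_\de)\big)=-{\rm tr}\,\big(\nabla^2\Phi(-\nabla u_\de)\,\nabla^2u_\de\big)
\]
are locally bounded from below, uniformly in $\de$, and they converge a.e. to the mean curvature of the level sets. Fatou's lemma gives \eqref{divY} when $\psi$ vanishes on $\Pi$. For general $\psi$ we use this with $\psi\min\{1,x_1/\e\}$. Since $Y\cdot e_1\ge-x_1/u$, the resulting error is at most $\int_{\{x_1<\e\}}\psi/u$, which tends to $0$ with $\e$. The claim is proved.

\medskip
\noindent{\it Step three:} Let $\chi\in C^\infty_c((0,r))$, with $\chi\ge0$ and $\int\chi=1$. For $s>0$ set
\[
u_s(z,y)=u(z,y-s)\,,\qquad d_s=\frac{u_s-u}s\ge0\,,\qquad\zeta=(T-y)\,\vphi(z)\,.
\]
The function $\psi=\zeta\,\chi(u)\,d_s$ is admissible in \eqref{divY}. Vertical translations are isometries, so $F(-\nabla u_s)\le1$. Hence \eqref{Y} gives $-Y\cdot\nabla d_s\le0$, and we obtain
\[
\int h_r\,\zeta\,\chi(u)\,d_s\le\int\big(\zeta\,\chi'(u)-\chi(u)\,Y\cdot\nabla\zeta\big)\,d_s\,.
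\]
As $s\to0$, $d_s\to-\pa_yu$ a.e. and boundedly. An integration by parts in $y$ gives $\int\zeta\chi'(u)(-\pa_yu)=-\int\vphi\chi(u)$. Therefore
\begin{equation}\label{prelimit}
\int\vphi\,\chi(u)\le\int_B\int_\R\Big[\vphi\,Y\cdot\nabla y-(T-y)\big(Y\cdot\nabla\vphi+h_r\vphi\big)\Big]\,\chi(u)\,(-\pa_yu)\,dy\,dm\,.
\end{equation}

\noindent{\it Step four:} We let $r\to0$. For every $z\in B'$, $\chi(u)(-\pa_yu)\,dy$ is a probability measure whose support shrinks to $b(z)$. If $z\in N_0$, then $b$ is smooth near $z$. In that case $h_r(z)\to h^+(z)$, and $Y$ tends to $\nu(z,b(z))+w$ on the support of this measure. The term in brackets is uniformly bounded. By dominated convergence, the right-hand side of \eqref{prelimit} tends to that of \eqref{key}.

The functions $v_r=\int_0^u\chi$ converge to $1_U$ on $B'\times\R$, and $F(-\nabla v_r)=\chi(u)$. By lower semicontinuity, $U$ has locally finite perimeter and \eqref{key} holds. The left-hand side of \eqref{key} is non-negative. Dividing by $T$ and letting $T\to\infty$, we get \eqref{super}.
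\end{proof}

\subsection{A calibration along chords}\label{sec calib}

\begin{proof}[Proof of Theorem \ref{thm ineq}]
{\it Step one:} By Lemma \ref{lem young} we may apply Proposition \ref{prop super}, both to $E$ and to its reflection. A bounded function whose subgraph has locally finite perimeter is in $BV_{loc}$. Since $a$ and $b$ are locally independent of $y$, they belong to $BV_{loc}(E)$. We apply \eqref{super} with $B=\{z:(z,y_0)\in E\}$ and integrate in $y_0$. This shows that $\lambda^+\ge0$, and in the same way $\lambda^-\ge0$. Set
\[
Z=\frac{\nu^++\nu^-}2\,,\qquad\bar h=\frac{h^++h^-}2\,,\qquad\lambda=\frac{\lambda^++\lambda^-}2\,.
\]
Then $|Z|\le1$, and $Z$ extends continuously from $E$ to the points of $\Gamma$.

\medskip
\noindent{\it Step two:} We prove that
\begin{equation}\label{HK}
\lambda(E)+\int_E\bar h\le\int_\Gamma Z\cdot\nu\,d\mu+\mu(\S\setminus\Gamma)+\s\,\H^{n-1}(W)\,.
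\end{equation}
Let $d=\dist(\cdot,\S)$ and $\vphi_r=1_E\min\{1,(d/r-1)^+\}$. These Lipschitz functions have compact support in $E$, and increase to $1_E$ as $r\to0$. By \eqref{lambda},
\begin{equation}\label{test}
\int\vphi_r\,d\lambda+\int_E\bar h\,\vphi_r=-\int Z\cdot\nabla\vphi_r+\s\int_\Pi\vphi_r\,d\H^{n-1}\,.
\end{equation}
The last term tends to $\s\H^{n-1}(W)$.

Let $O$ be an open neighborhood of a compact set $L$. By Lemma \ref{lem density}, for small $r$ the set $L\cap\{d<2r\}$ is covered by at most $Cr^{1-n}\mu(O)$ balls of radius $4r$. Hence $\int_L|\nabla\vphi_r|\le C\mu(O)$. Thus every weak limit of the measures $|\nabla\vphi_r|\,dx$ is bounded by $C\mu$. Near regular points these measures converge to $\mu$. So they converge to $\mu$ on $M$.

Now let $\zeta\in C_c(M;[0,1])$ with $\S\cap\spt\zeta\subset\Gamma$. Near $\Gamma$ the field $Z$ is continuous and $-\nabla d$ tends to $\nu$. Therefore
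\[
\limsup_{r\to0}\Big(-\int Z\cdot\nabla\vphi_r\Big)\le\int\zeta\,Z\cdot\nu\,d\mu+\int(1-\zeta)\,d\mu\,.
\]
We let $\zeta$ increase to $1$ on $\Gamma$, and deduce \eqref{HK} from \eqref{test}.

\medskip
\noindent{\it Step three:} We test \eqref{crit} with a field equal to $y\,\pa_y$ near $\overline E$. Since $\pa_y$ is a Killing field, $\Div^E(y\,\pa_y)=1-\nu_y^2$. On each sheet of $\Gamma$ we have $d\mu=dm/(f|\nu_y|)$. Using \eqref{vertical}, we find
\begin{equation}\label{mink}
\int_\Gamma(1-\nu_y^2)\,d\mu+\mu(\S\setminus\Gamma)+\s\,\H^{n-1}(W)=\int_{N_0}\sum(b\,h^+-a\,h^-)\,dm\,.
\end{equation}
The number of chords is integrable on $N_0$, because $\mu$ is finite. Observe that
\[
b\,h^+-a\,h^--(b-a)\,\bar h=\beta\,(h^+-h^-)\,.
\]
Subtracting \eqref{mink} from \eqref{HK}, we thus obtain
\[
\lambda(E)+\int_\Gamma(1-\nu_y^2-Z\cdot\nu)\,d\mu\le\int_{N_0}\sum\beta\,(h^+-h^-)\,dm\,.
\]
At the upper endpoint of a chord, the integrand on the left equals $(\nu^+-\nu^-)\cdot\nu^+/2$, and $\nu^+/(f|\nu_y|)=-\nabla b$. At the lower endpoint it equals $(\nu^--\nu^+)\cdot\nu^-/2$, and $\nu^-/(f|\nu_y|)=\nabla a$. The two endpoints together contribute $(\nu^--\nu^+)\cdot\nabla\beta\,dm$. This proves \eqref{main ineq}.
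\end{proof}

\section{Symmetry of critical sets}
We prove Theorem \ref{thm main} in section \ref{sec proof main}, Theorems \ref{thm HxR} and \ref{thm cap} in section \ref{sec proof class}, and Proposition \ref{prop example} in section \ref{sec example}.

\subsection{The reflection theorem}\label{sec proof main}
As in \cite{CCDM}, the identity $\nabla\beta=0$ does not by itself make $\beta$ constant. We show that the singular part of $D\beta$ is carried by a set that is too small to disconnect a ball.

\begin{proof}[Proof of Theorem \ref{thm main}]
Since $h^+=h^-=h$, \eqref{main ineq} and \eqref{monotone} give $\lambda^\pm=0$ and $\nabla\beta=0$ over $N_0$. Fix a point $(z_0,y_0)\in E\cap M^\circ$, and a small ball $B$ centered at $z_0$ such that $\overline B\times[y_0-\e,y_0+\e]\subset E\cap M^\circ$. On this cylinder $a$, $b$ and $\nu^\pm$ depend only on $z$. So $\lambda^+=0$ reads
\begin{equation}\label{eq}
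\int_B(\nu^+\cdot\nabla\vphi+h\,\vphi)\,dm=0\qquad\text{for every }\vphi\in C^1_c(B)\,.
\end{equation}

\noindent{\it Step one:} We prove that the subgraph $U$ of $b$ minimizes $P(U)-\int_Uh$ under compact perturbations in $B\times\R$. For $0\le\vphi\in C^1_c(B)$, write $P_\vphi(U)=\int_{\pa^*U}\vphi\,d\H^{n-1}$. By the divergence theorem,
\[
\int_{\pa^*U}\vphi\,w\cdot\nu_U\,d\H^{n-1}=\int_Bb\,w\cdot\nabla\vphi\,dm\,.
\]
Hence \eqref{key} and \eqref{eq} give
\begin{equation}\label{upper}
P_\vphi(U)\le\int_B\Big[\vphi\,\frac{\nu_y^+}f+b\,(\nu^+\cdot\nabla\vphi+h\vphi)\Big]\,dm\,.
\end{equation}
Let $U'$ have locally finite perimeter, with $U'\Delta U\Subset B\times\R$. Choose $y_1$ such that both sets contain $B\times(-\infty,y_1+1)$, and put
\[
b'(z)=y_1+\H^1(\{y>y_1:(z,y)\in U'\})\,.
\]
The field $\tilde\nu=\nu^++\nu_y^+\pa_y/f$ has unit length. Let $\psi$ be smooth, equal to $1$ for $y\le y_1$ and to $0$ for large $y$. Using \eqref{eq} on each horizontal slice, with test function $\vphi\psi$, we find
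\[
\int\vphi\,|\nabla\psi|\ge-\int\vphi\,\tilde\nu\cdot\nabla\psi=\int_B\vphi\,\frac{\nu_y^+}f\,dm+\int_{\{y>y_1\}}\psi\,(\nu^+\cdot\nabla\vphi+h\vphi)\,.
\]
We let $\psi$ converge strictly to $1_{U'}$ over $\spt\vphi$, and use \eqref{eq} once more to remove the term containing $y_1$. This gives
\[
P_\vphi(U')\ge\int_B\Big[\vphi\,\frac{\nu_y^+}f+b'\,(\nu^+\cdot\nabla\vphi+h\vphi)\Big]\,dm\,.
\]
Take $\vphi=1$ near $\p(U'\Delta U)$ and subtract \eqref{upper}. We obtain $P_\vphi(U')-P_\vphi(U)\ge\int h\,(1_{U'}-1_U)$, as required.

\medskip
\noindent{\it Step two:} Let $S$ be the support of $D1_U$ in $B\times\R$. It is bounded in the vertical direction. By the regularity theory for such minimizers (\cite[Part III]{Mag}; see \cite{Mor} for Riemannian metrics), $S$ is a smooth hypersurface of mean curvature $h$ outside a relatively closed set $S_0$. The set $S_0$ has dimension at most $n-8$, and is empty if $n\le7$.

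Since $U$ is a subgraph, $J=\nu_U\cdot\pa_y\ge0$ on $S\setminus S_0$. Vertical translations preserve the metric and $h$, so $J$ solves the linearized equation, which has the form $\Delta_SJ+qJ=0$ with $q$ smooth. By the strong maximum principle, on each component $S'$ of $S\setminus S_0$ either $J>0$ or $J\equiv0$.

Suppose that $J\equiv0$ on $S'$. Then $\pa_y$ is tangent to $S'$, and $\H^{n-2}(\p(S'))>0$. So we can find $z\in\p(S')\setminus\p(S_0)$. The intersection of $S'$ with the vertical line over $z$ is non-empty, open and closed in this line. This is impossible, because $S$ is vertically bounded.

Thus $J>0$ on $S\setminus S_0$. Over the open set $B\setminus\p(S_0)$, the set $S$ is therefore locally a finite union of smooth graphs, each with $U$ immediately below it and the complement of $U$ immediately above it. There can be only one such graph. We conclude that $b$ agrees a.e. with a smooth function on $B\setminus\p(S_0)$.

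\medskip
\noindent{\it Step three:} The same argument applies to $a$. Hence there is a relatively closed set $L\subset B$, with $\H^{n-2}(L)=0$, outside which $\beta$ agrees a.e. with a smooth function. The gradient of this function vanishes over $N_0$, and hence everywhere. A closed $\H^{n-2}$-negligible set does not disconnect an $(n-1)$-dimensional ball. So $\beta$ is a.e. constant on $B$.

It follows that on each component $\Om$ of $E$ the function $\beta$ is a.e. equal to a constant $c$. Distinct chords over the same point have distinct barycenters. Therefore almost every non-empty vertical section of $\Om$ is a single interval centered at $c$. By Remark \ref{rem rep}, $\Om$ contains every connected open set that it contains up to a null set. So the same property holds for \emph{every} section, and $\Om$ has the stated form with $v=b-c$. For the same reason, $b$ agrees everywhere on $B\setminus\p(S_0)$ with the smooth function found in step two.
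\end{proof}

\subsection{Constant mean curvature}\label{sec proof class}
Let $E$ be as in Theorem \ref{thm HxR} or Theorem \ref{thm cap}. By Remark \ref{rem bounded}, $E$ is bounded. Identity \eqref{mink} gives
\[
h\,|E|=\int(1-\nu_y^2)\,d\mu+\s\,\H^{n-1}(W)\,.
\]
In these spaces a bounded set of positive volume cannot have $\nu_y^2=1$ $\mu$-a.e., so $h>0$.

Let $\{\Om_j\}$ be the components of $E$. Each regular point lies on the boundary of exactly one of them. So \eqref{crit} reads
\begin{equation}\label{sum}
\sum_j\de_j(X)=0\,,\qquad\de_j(X)=\int_{\pa\Om_j}(\Div^EX-h\,X\cdot\nu)\,d\mu+\s\int_{\Om_j\cap\Pi}\Div^\Pi X\,d\H^{n-1}\,.
\end{equation}
We use this identity to exclude corners at which different components could balance each other.

\begin{proof}[Proof of Theorem \ref{thm HxR}]
{\it Step one:} Let $\Om$ be a component. By Theorem \ref{thm main} with $N=\Hyp^{n-1}$ and $f=1$,
\[
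\Om=\{(\xi,t):\xi\in D\,,\ |t-c|<v(\xi)\}\,.
\]
Let $o$ be the circumcenter of $D$, let $\gamma$ be a geodesic of $\Hyp^{n-1}$ through $o$, and let $P$ be the totally geodesic hyperplane orthogonal to $\gamma$ at $o$. In Fermi coordinates along $\gamma$, the space $\Hyp^{n-1}\times\R$ is of type (R), with $N=P\times\R$ and $f=\cosh\dist(\cdot,o)$. Theorem \ref{thm main} gives a reflection that preserves $\Om$. It must fix $o$, so it is the reflection across $P\times\R$. Moreover, $D\cap\gamma$ is connected.

As $\gamma$ is arbitrary, $D$ is a ball $B_R(o)$ and $v$ is radial. The set where $v$ is not smooth is rotationally invariant and has dimension less than $n-2$, so it is contained in $\{o\}$. The function $s=-v'/\sqrt{1+v'^2}$ satisfies
\[
(s\,\sinh^{n-2}\rho)'=h\,\sinh^{n-2}\rho\qquad\text{on }(0,R)\,.
\]
Since $|s|<1$ and $n\ge3$, we get $s=s_h$, with $s_h$ as in \eqref{s}. In particular $s_h(R)\le1$, and $v$ decreases to a limit $v_R\ge0$. As $\coth$ is decreasing, \eqref{s} implies
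\begin{equation}\label{coth}
(n-2)\,s_h(\rho)\coth\rho<h\qquad\text{for every }\rho>0\,,
\end{equation}
that is, $s_h'>0$. The boundary of $\Om$ consists of two graphs and of the cylinder $\pa D\times[c-v_R,c+v_R]$. If $v_R>0$, the cylinder contains regular points, so its mean curvature $(n-2)\coth R$ equals $h$.

\medskip
\noindent{\it Step two:} Fix $o_*\in\Hyp^{n-1}$, and let $X$ be the horizontal field $\nabla\cosh\dist(\cdot,o_*)$, cut off far from $E$. Its divergence is positive on $\overline E$. We integrate by parts on each smooth piece of $\pa\Om_j$. The conormals of the cylinder are vertical and do not contribute. With the notation of step one,
\[
\de_j(X)=2\sqrt{1-s_h(R_j)^2}\int_{\pa D_j}X\cdot\nu_{D_j}\,d\H^{n-2}=2\sqrt{1-s_h(R_j)^2}\int_{D_j}\Div X\ge0\,.
\]
By \eqref{sum}, $s_h(R_j)=1$ for every $j$. Then \eqref{coth} gives $h>(n-2)\coth R_j$. Hence $h>n-2$, $R_j=R_h$, and $v_{R_j}=0$. So each $\Om_j$ is a copy of $\mathcal B_h$. There are finitely many of them because $|E|<\infty$.
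\end{proof}

\begin{proof}[Proof of Theorem \ref{thm cap}]
{\it Step one:} Write $x=(x_1,x')$. Theorem \ref{thm main} applies to a component $\Om$ in every direction parallel to $\Pi$, and each of the resulting reflections fixes the center of mass of $\Om$. After a translation parallel to $\Pi$, we thus have
\[
\Om\cap M^\circ=\{t_-<x_1<t_+\,,\ |x'|<\rho(x_1)\}\,,\qquad\rho>0\,.
\]
If $\rho$ were not smooth at some point, $v$ would fail to be smooth on a set of dimension $n-2$. So $\rho$ is smooth. It solves the equation of hypersurfaces of revolution with mean curvature $h$, which has the first integral
\[
\frac{\rho^{n-2}}{\sqrt{1+\rho'^2}}-\frac{\rho^{n-1}}R={\rm const}\,.
\]
If $\liminf_{t\to t_+}\rho(t)>0$, then $\S$ contains a flat disk, and hence regular points with zero mean curvature. This contradicts $h>0$. So the lower limit is zero, and since $n\ge3$ the constant is zero too. Near a point where $\rho<R$, the profile is then an arc of a circle of radius $R$ centered on the axis. By uniqueness for the second order equation, so is the whole profile. If $t_->0$, the same argument shows that $\rho$ vanishes at $t_-$. Thus $\Om_j=M\cap B_R(x_j)$, with $x_j\cdot e_1=\kappa_jR$ and $\kappa_j>-1$.

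\medskip
\noindent{\it Step two:} Let $X=(0,x')$ near $\overline E$. If $\kappa_j\ge1$, then $\de_j(X)=0$. If $\kappa_j<1$, an integration by parts gives
\[
\de_j(X)=(n-1)\,(\s-\kappa_j)\,\H^{n-1}(\Om_j\cap\Pi)\,.
\]
In this case $B_R(x_j)$ touches $E$ from inside along the contact line, where $-\nu\cdot e_1=\kappa_j$. Lemma \ref{lem young} gives $\kappa_j\le\s$. All the terms in \eqref{sum} are therefore non-negative, and so $\kappa_j=\s$ whenever $\kappa_j<1$. The volumes of the components are bounded from below, so there are finitely many of them.
\end{proof}

\subsection{A hydrophilic counterexample}\label{sec example}

\begin{proof}[Proof of Proposition \ref{prop example}]
{\it Step one:} Write $\rho=|x'|$. Fix $\alpha\in(0,\pi/2)$ and put $\rho_0=\sin\alpha$. The cap $E_0=M\cap B_1(-\cos\alpha\,e_1)$ has mean curvature $n-1$ and contact angle $\alpha$. It is the region under a graph over $\{\rho<\rho_0\}$. For $\rho\ge\rho_0$ let
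\[
s(\rho)=\rho-2\,\rho_0^{n-1}\rho^{2-n}\,,
\]
so that $s(\rho_0)=-\sin\alpha$ and $\rho^{2-n}(\rho^{n-2}s)'=n-1$. As long as $|s|<1$, the graph $x_1=v(\rho)$ with
\[
v(\rho)=-\int_{\rho_0}^\rho\frac s{\sqrt{1-s^2}}
\]
has mean curvature $n-1$. It is a piece of nodoid.

The derivative $s'$ decreases strictly from $2n-3$ to $1$. So $\omega=d\rho/ds$ is a strictly increasing function of $s$, with values in $[1/(2n-3),1)$. In the variable $s$,
\[
v=-\int_{-\sin\alpha}^s\frac{t\,\omega(t)}{\sqrt{1-t^2}}\,dt\,.
\]
This function increases for $s<0$ and decreases for $s>0$. It is negative at $s=\sin\alpha$, because $\omega$ is strictly increasing. It therefore vanishes at a unique positive value $s=\sin\theta$, where $\theta\in(0,\alpha)$ depends continuously on $\alpha$. Comparing the rise of $v$ with its fall, we find
\[
\frac{1-\cos\alpha}{2n-3}\le1-\cos\theta\le1-\cos\alpha\,.
\]
As $\alpha$ ranges over $(0,\pi/2)$, $\cos\theta$ thus takes every value in $(\frac{2n-4}{2n-3},1)$. We choose $\alpha$ so that $\cos\theta=-\s$.

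\medskip
\noindent{\it Step two:} Let $\rho_1$ be defined by $s(\rho_1)=\sin\theta$, and set
\[
E_1=\{\rho_0<\rho<\rho_1\,,\ 0\le x_1<v(\rho)\}\,,\qquad E=E_0\cup E_1\,.
\]
Up to a null set, $W$ is the disk $\{\rho<\rho_1\}$ in $\Pi$. Let $X$ be tangent to $\Pi$, let $h=n-1$, and let $e_\rho$ be the radial unit vector. After an integration by parts, the left-hand side of \eqref{crit} reduces to integrals of $X\cdot e_\rho$ over two spheres in $\Pi$. On $\{\rho=\rho_0\}$ the coefficient is $\cos\alpha$ from the cap and $-\cos\alpha$ from the ring. On $\{\rho=\rho_1\}$ it is $\cos\theta$ from the ring and $\s$ from the wetted region. Both sums vanish, so $E$ is $h$-critical.

The sphere $\Pi\cap\{\rho=\rho_0\}$ is contained in $\S$, so $E_1$ is a connected component of $E$. Lines that are parallel and close to $\Pi$, and pass near the axis, meet $E_1$ in two intervals. Hence $E_1$ is not Steiner symmetric in any direction parallel to $\Pi$.
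\end{proof}

\begin{thebibliography}{CCDM}

\bibitem[Ale]{Ale} A. D. Alexandrov, A characteristic property of spheres, \emph{Ann. Mat. Pura Appl.} 58 (1962).

\bibitem[All]{All} W. K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972).

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[BM]{BM} J. Bernstein, F. Maggi, Symmetry and rigidity of minimal surfaces with Plateau-like singularities, \emph{Arch. Ration. Mech. Anal.} 239 (2021).

\bibitem[Bre]{Bre} S. Brendle, Constant mean curvature surfaces in warped product manifolds, \emph{Publ. Math. IH\'ES} 117 (2013).

\bibitem[Bro]{Bro} F. Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000).

\bibitem[BF]{BF} D. Bucur, I. Fragal\`a, Alexandrov theorem for general nonlocal curvatures: the geometric impact of the kernel, arXiv:2202.03180.

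\bibitem[CC]{CC} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, American Mathematical Society, 1995.

\bibitem[CCDM]{CCDM} F. Cagnetti, M. Colombo, G. De Philippis, F. Maggi, Rigidity of equality cases in Steiner's perimeter inequality, \emph{Anal. PDE} 7 (2014).

\bibitem[DM]{DM} M. G. Delgadino, F. Maggi, Alexandrov's theorem revisited, \emph{Anal. PDE} 12 (2019).

\bibitem[DEGL]{DEGL} L. De Masi, N. Edelen, C. Gasparetto, C. Li, Regularity of minimal surfaces with capillary boundary conditions, arXiv:2405.20796.

\bibitem[DKS]{DKS} A. De Rosa, S. Kolasi\'nski, M. Santilli, Uniqueness of critical points of the anisotropic isoperimetric problem for finite perimeter sets, \emph{Arch. Ration. Mech. Anal.} 238 (2020).

\bibitem[DNR]{DNR} A. De Rosa, R. Neumayer, R. Resende, Rigidity of critical points of hydrophobic capillary functionals, arXiv:2509.22532.

\bibitem[HHW]{HHW} R. Haslhofer, O. Hershkovits, B. White, Moving plane method for varifolds and applications, arXiv:2003.01505.

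\bibitem[HH]{HH} W.-T. Hsiang, W.-Y. Hsiang, On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I, \emph{Invent. Math.} 98 (1989).

\bibitem[KT]{KT} T. Kagaya, Y. Tonegawa, A fixed contact angle condition for varifolds, \emph{Hiroshima Math. J.} 47 (2017).

\bibitem[LYY]{LYY} Y. Y. Li, X. Yan, Y. Yao, Symmetry of hypersurfaces with ordered mean curvature in one direction, \emph{Calc. Var. Partial Differential Equations} 60 (2021).

\bibitem[Mag]{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MS]{MS} F. Maggi, M. Santilli, Rigidity and compactness with constant mean curvature in warped product manifolds, arXiv:2303.03499.

\bibitem[MR]{MR} S. Montiel, A. Ros, Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures, in \emph{Differential geometry}, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991.

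\bibitem[Mor]{Mor} F. Morgan, Regularity of isoperimetric hypersurfaces in Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem[Sch]{Sch} R. Sch\"atzle, Quadratic tilt-excess decay and strong maximum principle for varifolds, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 3 (2004).

\bibitem[Sim]{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Wen]{Wen} H. C. Wente, The symmetry of sessile and pendent drops, \emph{Pacific J. Math.} 88 (1980).

\bibitem[Whi]{Whi} B. White, Controlling area blow-up in minimal or bounded mean curvature varieties, \emph{J. Differential Geom.} 102 (2016).

\bibitem[XZ]{XZ} C. Xia, X. Zhang, Alexandrov-type theorem for singular capillary CMC hypersurfaces in the half-space, arXiv:2304.01735.

\end{thebibliography}

\end{document}
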